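# Representing binary quadratic forms by quaternary forms under GRH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Generalized Riemann Hypothesis, we prove the local–global principle for primitive representations of binary forms of fundamental discriminant by an arbitrary positive definite quaternary form. More generally, the discriminant may have bounded square part. No splitting condition is imposed, and we obtain an asymptotic formula for the number of representations. The proof adapts Shubin's treatment of the variance in Linnik's problem to a ternary genus of growing determinant.

## 1. Introduction

All lattices are positive definite, with an integer-valued quadratic form $Q$. We put $(x,y)=Q(x+y)-Q(x)-Q(y)$ and write $\det$ for the Gram determinant of this pairing. Let $r^*(M,L)$ be the number of isometric embeddings $M\to L$ with primitive image, and let $r^*(M,\operatorname{gen}L)$ be Siegel's weighted average over the genus of $L$. The average is positive exactly when $L_p$ primitively represents $M_p$ for every prime $p$.

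The local–global problem asks whether $L$ itself then represents $M$, once the minimum of $M$ is large.

### Previous results

Let $m$ and $n$ be the ranks of $M$ and $L$. Local–global principles were proved for $n\ge 2m+3$ by Hsia, Kitaoka and Kneser [HKK], in codimension at least 5 by Ellenberg and Venkatesh [EV], and in codimension at least 3 by Einsiedler, Lindenstrauss, Mohammadi and Wieser [ELMW]. In codimension 2 the principle, stated for the spinor genus, is a conjecture [KWY, Conjecture 1.1]. Duke and Schulze-Pillot [DS] proved the case $(m,n)=(1,3)$.

For $(m,n)=(2,4)$ the following was known.

* Schulze-Pillot [SP] showed that a positive proportion of the binary forms of a given discriminant are represented.
* Kim, Wieser and Yang [KWY] proved the conjecture for primitive forms $M$ such that $-\det M\det L$ is a nonzero square modulo two fixed odd primes. They use measure rigidity and obtain a lower bound of the right order. They also note that an asymptotic formula holds when $\min M$ is at most a small power of $\det M$.
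* Blomer, Brumley and Khayutin [BBK] proved the closely related mixing conjecture under GRH, for fundamental discriminants and maximal quaternion orders. Their method needs a product structure that exists only when $\det L$ is a square.

### The result

In this paper **GRH** means the Riemann Hypothesis for quadratic Dirichlet $L$-functions, for the $L$-functions of weight 2 newforms over $\mathbb Q$ with trivial character, and for their symmetric squares.

**Theorem 1.** *Assume GRH. There is an absolute constant $\delta>0$ with the following property. Let $L$ be a quaternary lattice and $c_0\ge1$. Let $M$ be a binary lattice whose determinant $D$ is divisible by no square larger than $c_0$, and put $q=\min M$. Then*
$$r^*(M,L)=r^*(M,\operatorname{gen}L)\Big(1+O_{L,c_0}\big(q^{-1/5}+(\log D)^{-\delta}\big)\Big).$$
*In particular, if $M$ is primitively represented by $L$ everywhere locally and $\min M$ is large in terms of $L$ and $c_0$, then $M$ is primitively represented by $L$.*

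The choice $c_0=4$ covers all fundamental discriminants $-D$. To my knowledge, for general $L$ neither the asymptotic formula nor the principle without splitting conditions was previously known, even under GRH.

The theorem has two limitations. It is conditional, and it does not treat discriminants with unbounded square part. It therefore does not contain the theorem of [KWY].

### The method

Shubin [Sh] bounds the variance of lattice points on a sphere in two steps. Waldspurger's formula turns the variance into a first moment of
$$L(\tfrac12,f)L(\tfrac12,f\otimes\eta)/L(1,\operatorname{Sym}^2f),$$
and the method of Soundararajan [So] and Harper [Ha] bounds this moment.

Representations of $M$ form orbits of a torus, of size about $\sqrt D$. Fixing a shortest vector of $M$ places each orbit in a ternary genus of size about $q\le\sqrt{D/3}$. Shubin's argument, in the level aspect, bounds the variance of the orbit in this genus by $qD^{-1/2}(\log D)^{\varepsilon}$. For typical $M$ we have $q\asymp\sqrt D$, so this just fails to give equidistribution.

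The argument also shows which forms carry the variance: their Hecke eigenvalues are biased by $(1+\eta(p))/\sqrt p$. We show that a test function on the quaternary genus restricts to forms with a different bias. The mismatch saves a power of $\log D$.

Passing through an intermediate group follows [EMV] and [BBK], where it is used for $q\le D^{1/2-\varepsilon}$. Separating two families of periods by their behaviour at small primes is an idea of [BB] and [BBR].

**Conventions.** Implied constants may depend on $L$, $c_0$, $\varepsilon$ and the test function $\Phi$ below, but never on $M$. The letter $A$ denotes absolute constants. We assume that $q$ is large, since otherwise our estimates are trivial.

## 2. Reduction to a torus period

Put $V=L\otimes\mathbb Q$ and $G=SO(V)$, and let $K_G\subset G(\mathbb A_f)$ be the stabiliser of $L$. For a group $J$ with $J(\mathbb R)$ compact, write $[J]=J(\mathbb Q)\backslash J(\mathbb A_f)$. Haar measure on $J(\mathbb A_f)$ is normalised so that $[J]$ has mass 1. Functions on $[G]/K_G$ are functions on the proper classes in the genus of $L$.

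**Proposition 2.** *Assume GRH. Let $M\subset L$ be a primitive sublattice as in Theorem 1, and let $T\subset G$ be its pointwise stabiliser. For every function $\Phi$ on $[G]/K_G$,*
$$\int_{[T]}\Phi=\int_{[G]}\Phi+O\big(q^{-1/5}+(\log D)^{-\delta}\big).$$

*Deduction of Theorem 1.* We may assume $r^*(M,\operatorname{gen}L)>0$ and fix an embedding $M\subset V$. By Witt's theorem it is unique up to $G(\mathbb Q)$. Let $L=L_1,\dots,L_h$ represent the proper classes, and let $\Omega$ be the set of lattices in the genus that contain $M$ primitively. Then
$$\sum_i\frac{\Phi(L_i)\,r^*(M,L_i)}{|SO(L_i)|}=\sum_{L'\in T(\mathbb Q)\backslash\Omega}\frac{\Phi(L')}{|T(\mathbb Q)\cap SO(L')|}.$$
Split $\Omega$ into $T(\mathbb A_f)$-orbits. The right side becomes a combination of integrals $\int_{[T]}\Phi(tL')\,dt$, with positive coefficients independent of $\Phi$. Proposition 2 applies to each integral, with some $L_i$ in place of $L$. Take $\Phi$ to be the indicator of the class of $L$, and divide by the case $\Phi=1$. ∎

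### The test function

Write $\mathrm{Cl}$ for the even Clifford algebra. The centre $F$ of $\mathrm{Cl}(V)$ is a real quadratic field or $\mathbb Q^2$. We have
$$G':=G/\{\pm1\}=\operatorname{Res}_{F/\mathbb Q}\big(\mathrm{Cl}(V)^\times/F^\times\big).$$
Let $\iota:G\to G'$ be the projection.

The obstruction to lifting an element of $G'(\mathbb Q)$ lies in $\mathbb Q^\times/\mathbb Q^{\times2}$, so it vanishes if it vanishes at all primes. Also $\prod_p\{\pm1\}\subset K_G$. Hence $\Phi$ descends to the closed image of $[G]$ in the profinite space $[G']$, and extends to a locally constant function on $[G']$.

Decompose the extension into finitely many irreducible components and average each over $\iota(K_G)$. We may thus assume that $\Phi=\Phi'\circ\iota$, where $\Phi'$ lies in an irreducible representation $\pi$, and that $\int_{[G]}|\Phi|^2=1$.

Fix nonzero, pairwise orthogonal vectors $u_1,\dots,u_4\in L$. Fix a finite set $S$ of primes, containing those up to $c_0$ and those dividing $2\prod Q(u_i)$. Enlarge $S$ so that, for $p\notin S$, the vector $\Phi'$ is fixed by the hyperspecial subgroup of $G'(\mathbb Q_p)$ attached to $L_p$. For $p\notin S$, the lattice $L_p$ is unimodular and $p^2\nmid D$.

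Let $p\notin S$ split in $F$. Then $\pi_p=\pi_{p,1}\otimes\pi_{p,2}$ is a representation of $PGL_2(\mathbb Q_p)^2$. Let $\lambda_1(p),\lambda_2(p)$ be the Hecke eigenvalues, normalised so that tempered means $|\lambda|\le2$. Put
$$b_p=\frac p{p+1}\lambda_1(p)\lambda_2(p).$$

**Lemma 3.** *There is an absolute constant $\kappa\in(0,1)$ with the following property. If $\dim\pi>1$, there is a set $\mathcal P$ of primes split in $F$, of lower density at least $\kappa$, such that for $p\in\mathcal P$ one of the $\pi_{p,i}$ is tempered and $\operatorname{dist}(b_p,\{0,2\})\ge\kappa$.*

*Proof.* If $F$ is a field, then by Jacquet–Langlands $\pi$ corresponds to a Hilbert cusp form of parallel weight 2. Otherwise $\pi=\pi_1\otimes\pi_2$, and each factor is a character or corresponds to a weight 2 newform.

The eigenvalues of these cusp forms lie in $[-2,2]$ (Deligne, Blasius). Without complex multiplication (CM), they follow the semicircle law [BGG]. With CM, they follow the arcsine law on the primes that split completely in any fixed Galois extension of $\mathbb Q$ containing the CM field (Hecke).

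Suppose first that no factor is a character. If all the forms involved have CM, restrict to the primes that split completely in the Galois closure of their CM fields. These have density at least $1/8$. If exactly one of $\pi_1,\pi_2$ has CM, call it $\pi_1$. If $F$ is a field, we may order the two places above each $p$ as we wish.

In every case the primes with $\frac14\le|\lambda_1(p)|\le\frac12$ have lower density at least an absolute positive constant. Those among them with $|\lambda_2(p)|<\kappa'$ have upper density $O(\kappa')$, with an absolute implied constant. The others satisfy $\kappa'/8\le|b_p|\le1$, and we take $\kappa'$ small.

If $\pi_2$ is a character, take the large primes with $\frac14\le|\lambda_1(p)|\le\frac12$. For these, $|b_p|=\sqrt p\,|\lambda_1(p)|\ge3$. ∎

## 3. The stabiliser of a shortest vector

Choose $v\in M$ with $Q(v)=q$. It is primitive in $L$. Put
$$\Lambda=L\cap v^\perp,\qquad H=SO(v^\perp),\qquad K_H=K_G\cap H(\mathbb A_f).$$
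Then $\det\Lambda\asymp q$ and $T\subset H$. Also $H=B^\times/\mathbb Q^\times$, where the definite quaternion algebra $B=\mathrm{Cl}(v^\perp)$ acts by conjugation.

We use Kloosterman's asymptotic formula in the uniform version of Malyshev [Ma]. For $x_0\in L$ and $m,n\ge1$,
$$\#\{x\in x_0+mL:Q(x)=n\}=c_L\,n\prod_p\beta_p+O(m^An^{3/4+\varepsilon}).\tag{1}$$
Here $c_L>0$ depends only on $\det L$, and $\beta_p$ is the $p$-adic density of solutions in $x_0+mL_p$.

**Lemma 4.** *Let $m$ be divisible by every prime in $S$. Let $\Psi$ be a function on $[G]$ invariant under the principal congruence subgroup $K_G(m)$. Then*
$$\int_{[H]}\Psi=\int_{[G]}\Psi+O\big(m^Aq^{-1/5}\|\Psi\|_\infty\big).$$
*Moreover $q^{1-\varepsilon}\ll1/\operatorname{vol}K_H\ll q\log\log q$.*

*Proof.* Consider the orbit $\mathcal O=K_G(m)v=\prod\mathcal O_p$. For $p\nmid m$, Witt's theorem for unimodular lattices shows that $\mathcal O_p$ consists of all primitive vectors of norm $q$.

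Let $p^a\,\|\,m$. We claim that $\mathcal O_p$ is cut out of the quadric $Q=q$ by congruences modulo $p^{a+b}$, where $b=O(1)$, and $b=0$ if $p\notin S$. Take $x\in\mathcal O_p$ and $x'\equiv x\pmod{p^{a+b}}$ with $Q(x')=q$. Choose $u=u_i$ such that $(u,x)$ has bounded valuation, and is a unit if $p\notin S$. Put
$$u'=u-\frac{Q(u)}{(u,x)}(x-x').$$
The product of reflections $s_{u'}s_u$ sends $x$ to $x'$. For suitable $b$ it is congruent to 1 modulo $p^a$, which proves the claim.

Let $\mathcal N(g)=\#(V\cap g\mathcal O)$. Apply (1) to the lattice $gL$, and impose primitivity by Möbius inversion. This gives
$$\mathcal N(g)=c_L\,q\prod_p\beta(\mathcal O_p)+O(m^Aq^{3/4+\varepsilon}),$$
where the densities $\beta(\mathcal O_p)$ do not depend on $g$.

For $p\nmid m$ the density is $1+O(p^{-2})$ if $p\nmid q$, and $1\pm p^{-1}+O(p^{-2})$ if $p\mid q$. By Hensel's lemma the product over $p\mid m$ is $\asymp m^{-3}$. So the main term lies between constant multiples of $m^{-3}q/\log\log q$ and $m^{-3}q\log\log q$.

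Since $G(\mathbb Q)$ is transitive on the vectors of norm $q$, unfolding gives
$$\int_{[G]}\Psi\,\mathcal N=\frac{\operatorname{vol}K_G(m)}{\operatorname{vol}(K_H\cap K_G(m))}\int_{[H]}\Psi.$$
Dividing by the case $\Psi=1$ proves the first assertion. The case $\Psi=1$, $m=\prod_{p\in S}p$ proves the second. ∎

### The bias of the test function

Let $\Sigma=S\cup\{p:p\mid q\}$. For $p\notin\Sigma$ we have $H(\mathbb Q_p)\cong PGL_2(\mathbb Q_p)$, with $K_{H,p}\cong PGL_2(\mathbb Z_p)$. Let $X_p$ denote $p^{-1/2}$ times the usual Hecke operator, and also its eigenvalue. These operators are self-adjoint and commute. Put $X_n=\prod_pX_p^{v_p(n)}$.

Let $I_n$ be the operator that averages over the double coset of $\operatorname{diag}(n,1)$ at the primes dividing $n$. Then $X_n$ is a nonnegative combination of the $I_d$ with $d\mid n$, of total mass at most $n$.

Let $\mu$ be a finite measure on systems $(X_p)$ indexed by some set of primes. We say that $\mu$ is **modelled** by independent random variables $\mathbf X_p\in[-2,2]$ if
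$$\int X_n\,d\mu=\mathbf E\,\mathbf X_n+O(n^Aq^{-1/5})$$
for every $n$ composed of those primes.

Suppose this holds. Let $x\ge7$ and $|\alpha_p|\le3$, put
$$Z=\sum_{p\le x}\frac{\alpha_p(X_p-\mathbf E\mathbf X_p)}{\sqrt p},$$
and let $\mathbf Z$ be the same sum in the model. Expanding the power shows that, for an absolute $\theta>0$,
$$\int Z^{2k}d\mu=\mathbf E\,\mathbf Z^{2k}+O(1)\qquad\text{if }x^{2k}\le q^\theta.\tag{2}$$
In this range, the inequalities of Khintchine and Markov give
$$\mu(|Z|\ge t)\ll\Big(\frac{C_1ks}{t^2}\Big)^k\qquad\text{for any } s\ge\max\Big(1,\sum_{p\le x}\frac{\alpha_p^2}p\Big),\tag{3}$$
where $C_1\ge1$ is absolute.

Let $\phi$ be the restriction of $\Phi$ to $[H]$.

**Lemma 5.** *Suppose $\dim\pi>1$. The joint spectral measure of $\phi$ for the operators $X_p$, $p\in\mathcal P\setminus\Sigma$, is modelled by variables with $\mathbf E\mathbf X_p=b_p/\sqrt p$.*

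*Proof.* For such $p$, identify $(L_p,Q/q,v)$ with $(M_2(\mathbb Z_p),\det,1)$. Then $\iota$ embeds $H(\mathbb Q_p)$ diagonally in $PGL_2(\mathbb Q_p)^2$.

Let $\tau\in\prod_{p\mid n}H(\mathbb Q_p)$ lie in the support of $X_n$. The function $g\mapsto\Phi(g\tau)\overline{\Phi(g)}$ is invariant under $K_G(n^2)$. By Lemma 4,
$$\int_{[H]}\phi(h\tau)\overline{\phi(h)}\,dh=\int_{[G]}\Phi(g\tau)\overline{\Phi(g)}\,dg+O(n^Aq^{-1/5}).$$

On the right, replace $g$ by $gk$ and average over $k\in K_G$. The group $\iota(K_{G,p})$ contains the image of $SL_2(\mathbb Z_p)^2$, and $SL_2(\mathbb Z_p)$ is transitive on each sphere about its fixed vertex in the Bruhat–Tits tree. Hence the integral equals $\prod_{p\mid n}\omega_{p,1}(\tau_p)\omega_{p,2}(\tau_p)$, where $\omega_{p,i}$ is the spherical function of $\pi_{p,i}$.

The product $\omega_{p,1}\omega_{p,2}$ is the matrix coefficient of the spherical unit vector of $\pi_{p,1}\otimes\pi_{p,2}$, restricted to the diagonal. This restriction is tempered, because one factor is tempered and the other is unitary. So the spectral measure of $X_p$ at this vector is supported in $[-2,2]$. Take it as the law of $\mathbf X_p$. Its mean is
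$$\frac{p+1}{\sqrt p}\cdot\frac{\sqrt p\,\lambda_1(p)}{p+1}\cdot\frac{\sqrt p\,\lambda_2(p)}{p+1}=\frac{b_p}{\sqrt p}.\qquad∎$$

## 4. A level adapted to the torus

Let $\Delta=\Lambda^\#/\Lambda$ be the discriminant group of $\Lambda$. We record two facts about $K_{H,p}$.

* It contains the image of $\mathrm{Cl}(\Lambda_p)^\times$. Indeed, conjugation by these units preserves the full Clifford order of $L_p$, which meets $V_p$ in $L_p$.
* It contains the kernel of the action of $SO(\Lambda_p)$ on $\Delta_p$, and equals this kernel if $p\notin S$. Indeed, the projection of $L_p$ to $v^\perp$ lies in $\Lambda_p^\#$, with equality if $p\notin S$.

The projection of $L$ gives a cyclic subgroup of $\Delta$ of index $i=O(1)$. An isometry of $\Delta$ acts on the cyclic group $i\Delta$ by a scalar $\alpha$ with $(\alpha^2-1)i^2\Delta=0$. There are $O(q^\varepsilon)$ such scalars, and each determines the isometry up to $O(1)$ choices. By Lemma 4,
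$$\operatorname{vol}SO(\widehat\Lambda)\ll q^{-1+\varepsilon},\qquad\text{where }\widehat\Lambda=\textstyle\prod_p\Lambda_p.\tag{4}$$

Put $N=L\cap M^\perp$ and $E=\mathrm{Cl}(M^\perp)=\mathbb Q(\sqrt{-D\det L})$, so that $T=E^\times/\mathbb Q^\times$. Let $\eta$ be the quadratic character of $E$. The discriminant of $E$ satisfies $|d_E|\asymp D$.

Write $T_p=T(\mathbb Q_p)$. Let $T_p^c$ be its maximal compact subgroup and $T_p^0$ the image of $\mathcal O_{E,p}^\times$. The index $e_p=[T_p^c:T_p^0]$ is the ramification index.

For $p\notin S$ we have $v_p(\det N)=v_p(D)\le1$. Hence $\mathrm{Cl}(N_p)=\mathcal O_{E,p}$ and $T_p^0\subset K_{H,p}$.

For $p\in S$, the valuations of $D$, of $[L:M\perp N]$ and of $\det N$ are bounded. So $\mathrm{Cl}(N_p)$ has bounded index in $\mathcal O_{E,p}$. Since $T_p^c$ acts on $M_p^\perp$ through multiplication by units of $\mathcal O_{E,p}$, its elements have bounded denominators on $L_p$.

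**Lemma 6.** *There is a compact open subgroup $K=\prod K_p$ of $H(\mathbb A_f)$, with $K_p=K_{H,p}$ for $p\notin\Sigma$, having the following properties.*

*(a) For $p\in\Sigma$ we have $T_p^c\subset K_p\subset T_p^cK_{H,p}$.*

*(b) If $p\in\Sigma$ splits in $E$, some isomorphism $H(\mathbb Q_p)\cong PGL_2(\mathbb Q_p)$ takes $T_p$ to the diagonal torus and $K_p$ to the Hecke congruence subgroup $K_0(p^f)$, with $f=f_p\ge1$.*

*(c) For $p\notin S$ we have $K_{H,p}\subset K_p\subset SO(\Lambda_p)$. For $p\in S$, the group $K_p$ contains the image of $1+p^a\mathrm{Cl}(\Lambda_p)$, with $a=O(1)$.*

*(d) The mass $\mathfrak m=1/\operatorname{vol}K$ satisfies $\mathfrak m\prod_{p\in\Sigma}e_p\ll q\log\log q$.*

*Proof.* Let $w$ be a primitive vector of $M$ orthogonal to $v$. By Lemma 4, (d) follows from two local inequalities:
$$\operatorname{vol}K_p\ge e_p\operatorname{vol}K_{H,p}\quad(p\in\Sigma\setminus S),\qquad\operatorname{vol}K_p\gg\operatorname{vol}K_{H,p}\quad(p\in S).$$

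*Non-split $p\in\Sigma$.* Put $K_p=T_p\cdot\bigcap_{t\in T_p}tK_{H,p}t^{-1}$.

If $p\in S$, the bounded denominators show that $K_p$ contains $K_{H,p}\cap K_G(p^a)$ with $a=O(1)$. If $p\notin S$ is inert, then $K_p=K_{H,p}$.

If $p\notin S$ is ramified, then $p\mid q$ and $p\,\|\,D$. So $v$ spans the radical of $M/pM$, we have $p\,\|\,q$, and $Q(w)$ is a unit. Hence $\Lambda_p=\mathbb Z_pw\perp N_p$. The group $T_p$ preserves this lattice and so normalises $K_{H,p}$. The element of $T_p$ acting as $-1$ on $N_p$ acts nontrivially on $\Delta_p\cong\mathbb Z/p$. Thus $[K_p:K_{H,p}]\ge2$.

*Split $p\in\Sigma$.* Let $y_\pm\in N_p$ be primitive vectors on the two isotropic lines. Put $j=1$ if $p\in S$ and $j=0$ otherwise. In $B_p$ define
$$\epsilon_\pm=\frac{y_\pm y_\mp}{(y_+,y_-)},\qquad\xi_\pm=p^jwy_\pm.$$
The $\epsilon_\pm$ are complementary idempotents spanning $\mathcal O_{E,p}$. We have $\epsilon_\pm\xi_\pm\epsilon_\mp=\xi_\pm$ and
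$$\xi_+\xi_-=\beta\epsilon_+,\qquad\beta=-p^{2j}Q(w)(y_+,y_-)\in p\mathbb Z_p.$$
So these four elements span the Eichler order
$$R=\begin{pmatrix}\mathbb Z_p&\mathbb Z_p\\ \beta\mathbb Z_p&\mathbb Z_p\end{pmatrix}.$$
Let $K_p$ be the image of $R^\times$. It has index 2 in the normaliser of $R$, and (b) holds. Property (a) follows from the factorisation
$$R^\times=\mathcal O_{E,p}^\times(1+\mathbb Z_p\xi_+)(1+\mathbb Z_p\xi_-),$$
whose last two factors lie in $\mathrm{Cl}(\Lambda_p)^\times$.

If $p\notin S$, then $y_+,y_-,w$ is a basis of $\Lambda_p$ and $R=\mathrm{Cl}(\Lambda_p)$. Hence $K_p\subset K_{H,p}\subset SO(\Lambda_p)$, and the last group normalises $R$. The rotation $y_\pm\mapsto y_\mp$, $w\mapsto-w$ acts nontrivially on $\Delta_p$. So the second inclusion is strict, and $K_p=K_{H,p}$.

If $p\in S$, then $y_+,y_-,w$ span a sublattice of bounded index, and $(y_+,y_-)$ has bounded valuation. So $p^aR\subset\mathrm{Cl}(\Lambda_p)\subset p^{-a}R$ with $a=O(1)$. This gives (c). It also shows that a subgroup of bounded index in $K_{H,p}$ normalises $R$, which gives the volume bound. ∎

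By (a) and (c), there is a bounded integer $C_2$ with $C_2k\widehat\Lambda\subset\widehat\Lambda$ for all $k\in K$. Thus the $K$-orbit of $\widehat\Lambda$ has bounded size, and (4) gives $\mathfrak m\gg q^{1-\varepsilon}$.

### The family of level $K$

The one-dimensional constituents of $L^2([H])$ are quadratic characters $\chi$ composed with the reduced norm. For $p\notin S$, the lattice $\Lambda_p$ contains a unimodular binary lattice, so every unit is the norm of an element of $\mathrm{Cl}(\Lambda_p)^\times$. Hence a character trivial on $K$ is unramified outside $S$, and there are $O(1)$ such characters.

Let $\mathcal F$ be the set of infinite-dimensional constituents $\sigma$ with $\sigma^K\ne0$. By Jacquet–Langlands each occurs once and corresponds to a weight 2 newform with trivial character. In particular it is tempered. By (c), $K$ contains a principal congruence subgroup of level $O(q)$ of a maximal order, so the conductor of $\sigma$ is $q^{O(1)}$.

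Give $\sigma\in\mathcal F$ the mass $\dim\sigma^K/\mathfrak m$. Write $\mathbb P$ for this measure and $\mathbb E$ for its integral. Finite subgroups of $H(\mathbb Q)$ have order at most 24, so for any compact open subgroup $K^*$,
$$\#([H]/K^*)\le24/\operatorname{vol}K^*.\tag{5}$$

**Lemma 7.** *For the primes $p\notin\Sigma$, the measure $\mathbb P$ is modelled by variables with the $p$-adic Plancherel laws. These laws are symmetric and have variance $1+1/p$.*

*Proof.* The product of the Plancherel laws is characterised by $I_n\mapsto1_{n=1}$. The characters contribute $O(1)$ to the trace of $I_n$ on $L^2([H]/K)$. So it suffices to prove
$$\mathfrak m^{-1}\operatorname{tr}I_n=1_{n=1}+O(n^Aq^{-1/3}).$$

Let $f_n$ be the uniform probability density on the double coset defining $I_n$. Then
$$\operatorname{tr}I_n=\int_{[H]}\sum_{\gamma\in H(\mathbb Q)}f_n(h^{-1}\gamma h)\,dh.$$
The identity contributes $\mathfrak m\,1_{n=1}$. Each coset of $K$ contains at most 24 of the elements $h^{-1}\gamma h$, so the integrand is at most $24\mathfrak m$. It remains to bound the measure of the set of $h$ for which some $\gamma\ne1$ contributes.

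Such a $\gamma$ satisfies $C_2n\gamma(h\Lambda)\subset h\Lambda$. Let $t+1$ be its trace on $v^\perp$. Then $t\in[-2,2)$ and $C_2nt\in\mathbb Z$. The orthogonal projection onto the axis of $\gamma$ is
$$(\gamma^2-t\gamma+1)/(2-t),$$
which has denominator $O(n^2)$ on $h\Lambda$. Hence $h\Lambda$ contains, with index $i\ll n^A$, an orthogonal sum of lattices of ranks 1 and 2.

The determinants of the two summands have product $i^2\det\Lambda$. There are $O(d^{1/2+\varepsilon})$ classes of binary lattices of determinant $d$, and each orthogonal sum has $O(i^A)$ overlattices of index $i$. So $h\Lambda$ lies in one of $O(n^Aq^{1/2+\varepsilon})$ classes. By (4), each class has measure $O(q^{-1+\varepsilon})$. ∎

## 5. The variance as a moment of $L$-functions

Let $P(\psi)=\int_{[T]}\psi$, and let $\|P\|_\sigma$ be the norm of $P$ on $\sigma^K$. Let $\phi_\sigma$ be the projection of $\phi$ to $\sigma$.

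By Lemma 6(a), averaging $\phi$ over $K$ is the same as averaging it over $\prod_{p\in\Sigma}T_p^c$. This leaves $P(\phi)$ unchanged and does not increase any $\|\phi_\sigma\|$.

A character $\chi$ has nonzero period only if $\chi\in\{1,\eta\}$. Since $D$ is large, $\eta$ is ramified at a prime outside $S$, so it is nontrivial on $K$. Therefore
$$\Big|P(\phi)-\int_{[H]}\phi\Big|\le\sum_{\sigma\in\mathcal F}\|P\|_\sigma\|\phi_\sigma\|.\tag{6}$$

Let $L^\Sigma$ denote a finite $L$-function with the Euler factors at $\Sigma$ removed, and put
$$\mathcal L(\sigma)=\left|\frac{L^\Sigma(\frac12,\sigma)L^\Sigma(\frac12,\sigma\otimes\eta)}{L^\Sigma(1,\operatorname{Sym}^2\sigma)}\right|.$$
Waldspurger's formula ([Wa]; see [YZZ, Theorem 1.4]), summed over an orthonormal basis of $\sigma^K$, reads
$$\|P\|_\sigma^2=\frac{c_1\,\mathcal L(\sigma)}{|d_E|^{1/2}L(1,\eta)^2}\prod_{p\in\Sigma}\frac{L_p(1,\eta)}{\zeta_p(2)}J_p,\qquad J_p=\sum_\psi\int_{T_p}\langle t\psi,\psi\rangle\,dt.\tag{7}$$
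Here $c_1$ is absolute, $\operatorname{vol}T_p^0=1$, and $\psi$ runs over an orthonormal basis of $\sigma_p^{K_p}$. At $p\notin\Sigma$ the normalised local factor is 1, because $\mathcal O_{E,p}\subset\mathrm{Cl}(\Lambda_p)\cong M_2(\mathbb Z_p)$.

We also use Littlewood's consequences of GRH (see [IK, §5.7]). Let $\Pi$ be $\eta$ or $\operatorname{Sym}^2\sigma$. Then, uniformly in $y$,
$$|\log L(1,\Pi)|+\Big|\sum_{p\le y}\frac{\lambda_\Pi(p)}p\Big|\ll\log\log\log D.\tag{8}$$

**Lemma 8.** *There is a function $\rho\ge1$ on $\mathcal F$, with $\mathbb E\rho^r\ll_r1$ for every $r\ge1$, such that for every $\mathcal A\subset\mathcal F$,*
$$\sum_{\sigma\in\mathcal A}\|P\|_\sigma^2\ll\frac q{\sqrt D}(\log\log D)^{O(1)}\,\mathbb E[\rho\,\mathcal L\,1_{\mathcal A}].$$

*Proof.* Put $d_p=\dim\sigma_p^{K_p}$. If $p\in\Sigma$ is not split, then $T_p\subset K_p$ and $J_p=e_pd_p$.

Let $p\in\Sigma$ be split. By Lemma 6(b) and newform theory [Ca], $\sigma_p^{K_p}$ is spanned by $d_p$ consecutive diagonal translates of the newvector. The Mellin transform in the Kirillov model identifies this space with the functions
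$$\hat\psi(t)=g(p^{-it})\,L_p(\tfrac12+it,\sigma),$$
where $g$ is a polynomial of degree less than $d_p$. The squared norm of $\psi$ is the mean of $|\hat\psi|^2$, and the torus integral is $|\hat\psi(0)|^2$. Thus $J_p$ is the squared norm of the functional $\psi\mapsto\hat\psi(0)$. By Cauchy–Schwarz,
$$J_p\le d_p\,\frac{\max_t|L_p(\frac12+it,\sigma)|^2}{\min_t|L_p(\frac12+it,\sigma)|^2}.$$
The ratio is at most $1+A/\sqrt p$. If $\sigma_p$ is ramified, it is at most $1+A/p$, because a trivial central character then forces $|\lambda_\sigma(p)|\le p^{-1/2}$.

Define $\rho(\sigma)=\prod(1+A/\sqrt p)$, over the split $p\in\Sigma$ at which $\sigma$ is unramified. The stated inequality follows from (7), (8) and Lemma 6(d).

To bound the moments of $\rho$, let $j$ be a product of distinct split primes of $\Sigma$. Apply (5) to the group obtained from $K$ by putting $PGL_2(\mathbb Z_p)$ at each $p\mid j$. An unramified $\sigma_p$ has $d_p=f_p+1$, so
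$$\mathbb P(\sigma\text{ is unramified at all }p\mid j)\le24\prod_{p\mid j}\frac{f_p+1}{p^{f_p-1}(p+1)}\le24\prod_{p\mid j}\frac2p.$$
Expanding the product $\rho^r$ gives $\mathbb E\rho^r\le24\prod_p(1+O_r(p^{-3/2}))\ll_r1$. ∎

Suppose $q\le D^{1/4}$. GRH gives $\mathcal L\ll D^\varepsilon$. By Lemma 8 and Cauchy–Schwarz, the right side of (6) is $O(D^{-1/8+\varepsilon})$. With Lemma 4, this proves Proposition 2 in this range.

From now on $D^{1/4}<q\le D^{1/2}$.

## 6. Which forms carry the variance

Put
$$\ell=\log\log q,\qquad z=q^{1/\ell^2},\qquad c_p=1+\eta(p).$$
Unless stated otherwise, sums over primes now omit $\Sigma$.

**Proposition 9.** *Let $a_p\in[-1,1]$ and $0\le u\le1$. Put $s=\sum_{p\le z}a_p^2/p$ and*
$$\mathcal A=\Big\{\sigma\in\mathcal F:\ \sum_{p\le z}\frac{a_pX_p}{\sqrt p}\ge\sum_{p\le z}\frac{a_pc_p}p+us\Big\}.$$
*Then $\mathbb E[\rho\,\mathcal L\,1_{\mathcal A}]\ll\exp(\varepsilon\ell-u^2s/2)$. In particular, taking all $a_p=0$ gives $\mathbb E[\rho\,\mathcal L]\ll e^{\varepsilon\ell}$.*

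*Proof.* **Step 1: a pointwise bound.** Write
$$\log\big(L(w,\sigma)L(w,\sigma\otimes\eta)\big)=\sum_n\nu(n)n^{-w},\qquad W_x(n)=n^{-1/\log x}\,\frac{\log(x/n)}{\log x}.$$
The coefficients $\nu(n)$ are bounded and supported on prime powers. Under GRH, Soundararajan's inequality in Chandee's form [Ch, Theorem 2.1] gives, for $e^2\le x\le q$,
$$\log\big|L(\tfrac12,\sigma)L(\tfrac12,\sigma\otimes\eta)\big|\le\sum_{n\le x}\frac{\nu(n)}{\sqrt n}W_x(n)+O\Big(\frac{\log q}{\log x}\Big).$$

We have $W_x(n)=1+O(\log n/\log x)$. So removing the Euler factors at $\Sigma$ cancels the terms with $p\in\Sigma$, up to an error
$$\ll\sum_{p\in\Sigma}\Big(\frac{\log p}{\sqrt p\,\log x}+\frac1p\Big)\ll\frac{\log q}{\log x}+\log\ell.$$

Cubes and higher powers contribute $O(1)$. For $p\notin\Sigma$ with $p\nmid D$ we have $\nu(p^2)=\lambda_{\operatorname{Sym}^2\sigma}(p)-1$. By (8), the squares contribute $-\log\log x+O(\log\ell)$. Hence, for a constant $C\ge1$,
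$$\log\mathcal L\le Y_x-\log\log x+C\frac{\log q}{\log x}+C\log\ell,\qquad Y_x=\sum_{p\le x}\frac{c_pW_x(p)X_p}{\sqrt p}.\tag{9}$$

**Step 2: a crude moment.** Taking $x=e^2$ shows that $\log\mathcal L\le C\log q$. For $\ell\le t\le C\log q$, take $x=q^{4C/t}$. Then $\log\mathcal L\ge t$ implies $Y_x\ge t/2$. Apply Lemma 7 and (3) with $k=\lfloor\theta t/(8C)\rfloor$ to get
$$\mathbb P(\log\mathcal L\ge t)\ll\big(O(\ell/t)\big)^k.$$
This is $O(e^{-5t})$ once $t/\ell$ exceeds a constant. Therefore $\mathbb E\mathcal L^4\ll e^{O(\ell)}$.

**Step 3: an exceptional set.** We may assume $\varepsilon<1$. Fix $x=q^{1/(\varepsilon\ell)}$, and let $Y'$ be the part of $Y_x$ with $p>z$. Put
$$Z=\sum_{p\le z}\frac{\alpha_pX_p}{\sqrt p},\qquad\alpha_p=c_pW_x(p)+ua_p.$$
Let $\mathcal E$ be the set on which $|Y'|>\varepsilon\ell$ or $|Z|>\ell^{4/3}$.

We have $\sum_{z<p\le x}1/p\ll\log\ell$ and $\sum_{p\le z}1/p\ll\ell$. So (3), with $k=\lfloor\theta\varepsilon\ell/2\rfloor$, gives $\mathbb P(\mathcal E)\ll\ell^{-k/2}$. By Hölder's inequality and Step 2,
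$$\mathbb E[\rho\,\mathcal L\,1_{\mathcal E}]\le(\mathbb E\rho^4)^{1/4}(\mathbb E\mathcal L^4)^{1/4}\,\mathbb P(\mathcal E)^{1/2}\ll e^{-\ell}.$$
This is acceptable, because $s\le\ell$.

**Step 4: the main part.** Outside $\mathcal E$, (9) and the definition of $\mathcal A$ give
$$\mathcal L\,1_{\mathcal A}\ll\exp\Big(Z-\ell-u\sum_{p\le z}\frac{a_pc_p}p-u^2s+(C+2)\varepsilon\ell\Big).\tag{10}$$

Put $r=1+\varepsilon$. If $|Z|\le\ell^{4/3}$, then
$$e^{rZ}\le2\cosh(rZ)\le4\sum_{0\le j\le\ell^{3/2}}\frac{(rZ)^{2j}}{(2j)!}.$$
The polynomial on the right is nonnegative everywhere, and (2) applies to each of its terms. The model variables are bounded and symmetric, with variance $1+1/p$. Hence
$$\mathbb E[e^{rZ}1_{\mathcal F\setminus\mathcal E}]\ll\mathbf E\cosh(r\mathbf Z)=\mathbf Ee^{r\mathbf Z}\ll\exp\Big(\frac{r^2}2\sum_{p\le z}\frac{\alpha_p^2}p\Big).$$
By Hölder's inequality and the moment bounds for $\rho$,
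$$\mathbb E[\rho\,e^Z1_{\mathcal F\setminus\mathcal E}]\ll\exp\Big(\frac r2\sum_{p\le z}\frac{\alpha_p^2}p\Big).$$

Since $c_p^2/2\le1+\eta(p)$, the bound (8) gives
$$\frac12\sum_{p\le z}\frac{\alpha_p^2}p\le\ell+u\sum_{p\le z}\frac{a_pc_p}p+\frac{u^2s}2+O(\log\ell).$$
The left side is also at most $5\ell$, so the factor $r$ costs at most $e^{5\varepsilon\ell}$. Combining this with (10) yields the bound $\exp((C+8)\varepsilon\ell-u^2s/2)$. As $C$ does not depend on $\varepsilon$, the proposition follows. ∎

## 7. Proof of Proposition 2

By Lemma 4, it remains to show that the right side of (6) is $O((\log D)^{-\delta})$.

If $\dim\pi=1$, then $\phi$ is a multiple of a character and every $\phi_\sigma$ vanishes. Otherwise take $\mathcal P$ and $\kappa$ from Lemma 3. Put
$$a_p=\operatorname{sgn}(b_p-c_p)\quad\text{for }p\in\mathcal P\setminus\Sigma,\ p\nmid D,$$
and $a_p=0$ for all other $p$. For $p\in\mathcal P\setminus\Sigma$ with $p\nmid D$ we have $c_p\in\{0,2\}$, so $a_p(b_p-c_p)\ge\kappa$. The primes dividing $qD$ have reciprocal sum $O(\log\ell)$, and therefore $\kappa\ell/2\le s\le\ell$.

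Let $\mathcal A$ be the set in Proposition 9 with $u=\kappa/2$. Since $q\le\sqrt D$, Lemma 8 and Proposition 9 give
$$\sum_{\sigma\in\mathcal A}\|P\|_\sigma^2\ll e^{\varepsilon\ell-\kappa^2s/8},\qquad\sum_{\sigma\in\mathcal F}\|P\|_\sigma^2\ll e^{\varepsilon\ell}.\tag{11}$$

Every $\sigma\in\mathcal F\setminus\mathcal A$ satisfies
$$\sum_{p\le z}\frac{a_p}{\sqrt p}\Big(X_p-\frac{b_p}{\sqrt p}\Big)<\sum_{p\le z}\frac{a_p(c_p-b_p)}p+\frac{\kappa s}2\le-\frac{\kappa s}2.$$
By Lemma 5, we may apply (3) to the spectral measure of $\phi$. Take $t=\kappa s/2$ and $k=\lfloor\kappa^2s/(4eC_1)\rfloor$. The condition $z^{2k}\le q^\theta$ holds because $k\le\ell$. We obtain
$$\sum_{\sigma\in\mathcal F\setminus\mathcal A}\|\phi_\sigma\|^2\ll e^{-k}.\tag{12}$$

Finally, split the sum in (6) into $\mathcal A$ and its complement, and apply Cauchy–Schwarz to each part. By (11), (12) and $\|\phi\|\ll1$,
$$\sum_{\sigma\in\mathcal F}\|P\|_\sigma\|\phi_\sigma\|\ll e^{\varepsilon\ell}\big(e^{-\kappa^2s/16}+e^{-k/2}\big).$$
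Here $s\ge\kappa\ell/2$, the constants $\kappa$ and $C_1$ are absolute, and $e^\ell=\log q\asymp\log D$. For small $\varepsilon$ the bound is therefore $O((\log D)^{-\delta})$ with an absolute $\delta>0$. This proves Proposition 2, and with it Theorem 1. ∎
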